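\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title[Isospectral K\"ahler metrics]{Isospectral K\"ahler Metrics and the Determinant of the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
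\subjclass[2020]{Primary: 58J53; Secondary: 58J52, 53C55}

\begin{abstract}
Let $(X,L)$ be a polarized K\"ahler manifold of dimension $n$ and let $\Delta_k$ be the Laplacian on sections of $L^k$. We form a height from the regularized determinant of $\Delta_0$ and finitely many heat invariants of $\Delta_0,\dots,\Delta_N$, where $N$ depends only on $n$. We prove that a bound on the height controls the curvature, the diameter and the injectivity radius. Consequently, the polarized K\"ahler manifolds with prescribed spectra of $\Delta_0,\dots,\Delta_N$ form a compact set in the $C^\infty$ topology. Nothing is assumed about curvature, Sobolev constants, topology or complex structure. This extends the compactness theorem of Osgood, Phillips and Sarnak from curves to projective manifolds of every dimension. On the moduli space of constant scalar curvature metrics the height is a proper function, which extends a theorem of Wolpert.
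\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Osgood, Phillips and Sarnak used $-\log\det\Delta$ as a height function on the space of metrics of a closed surface, and they proved two theorems about it. Among conformal metrics of a given area, the height is smallest for constant curvature \cite{OPS1}. Together with the heat invariants, the height confines the metric to a compact set \cite{OPS2}. In particular, isospectral sets of surfaces are compact in the $C^\infty$ topology. The second theorem rests on Wolpert's result that the height is proper on the moduli space of curves \cite{Wo}.

M\"uller and Wendland \cite{MW} proposed to carry this theory over to polarized K\"ahler manifolds $(X,L)$. Their spectral data are the Dolbeault Laplacians with coefficients in finitely many powers of $L$. They showed that a combination of the corresponding Quillen norms is essentially Mabuchi's K-energy, and obtained an analogue of the first theorem for K\"ahler-Einstein metrics. The minima of the K-energy are by now well understood \cite{BB}, \cite{CC}. The purpose of this paper is to prove the analogue of the second theorem, in all dimensions.

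For the scalar Laplacian, compactness in higher dimensions has been studied for a long time. In dimension three it was proved within a conformal class by Chang and Yang \cite{CY}, and under a lower bound for the lengths of closed geodesics by Anderson \cite{A}. Li, Wu and Zhou \cite{LWZ} recently derived such a bound from the spectrum. In real dimension four and higher, the published results that we know of need a further hypothesis, on the curvature, on the Sobolev constant or on the conformal class; see \cite{BPP}, \cite{Z}, \cite{LW}. One difficulty is that an $L^w$ bound for the curvature prevents concentration only if $w$ exceeds half the real dimension, and the scalar heat invariants of that order have no evident sign. Another is that the manifolds may collapse.

We follow \cite{MW} and let $L$ take part. A \emph{polarized K\"ahler manifold} will be a compact connected K\"ahler manifold $(X,g)$, with K\"ahler form $\omega$, together with a hermitian holomorphic line bundle $L$ of curvature $-i\omega$. Every K\"ahler metric in the class $2\pi c_1(L)$ of an ample line bundle occurs in this way. Let $n=\dim_\C X$. On sections of $L^k$ we have the operators
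\begin{equation}\label{0.1}
\square_k=\overline\partial^*\overline\partial,\qquad
\Delta_k=\nabla^*\nabla=2\square_k+nk .
\end{equation}
Thus $\Delta_0$ is the Laplace-Beltrami operator, and $\Spec(\Delta_k)$ carries the same information as the Dolbeault spectrum of $L^k$ in degree zero. The heat invariants $a_j(k)$ are defined by
\begin{equation}\label{0.2}
\Tr e^{-t\Delta_k}\sim\sum_{j\ge0}a_j(k)\,t^{j-n},\qquad t\to0 .
\end{equation}

The curvature of $L^k$ is parallel and looks the same at every point of every polarized manifold. Nevertheless, we show in section 2 that for each even $w$ a fixed finite linear combination of the $a_j(k)$ dominates $\int_X|\Rm|^w$, where $\Rm$ is the full curvature tensor of $X$. The reason is the following. For large $k$ the spectrum of $\square_k$ forms clusters, the Landau levels, and the splitting of the second excited level is governed by an endomorphism which determines $\Rm$. The limit $k\to\infty$ is not available to us. But in each fixed weight the heat coefficients, as functions of $kt$, lie in a universal space of finite dimension. Their behaviour for large $kt$ can therefore be read off from finitely many terms of their expansion at $kt=0$.

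In section 3 we pass from this estimate to an integral bound for the scale on which the metric is regular. No Sobolev constant is used. In section 4 we show that the determinant then prevents collapse.

These steps are combined in section 5. Given $N$, define the \emph{height} of a polarized K\"ahler manifold by
\begin{equation}\label{0.3}
\hh=-\log\det\Delta_0+\sum_{j,k=0}^Na_j(k)^2 .
\end{equation}

\begin{thm}\label{th0.1}
For every $n$ there is an integer $N=N(n)$ such that the following holds for polarized K\"ahler manifolds of dimension $n$.
\begin{enumerate}
\item[1)] The height is bounded from below. If $\hh\le\Lambda$, then
$$|\Rm|\le C,\qquad \inj(X,g)\ge C^{-1},\qquad \diam(X,g)\le C,$$
where $C$ depends only on $n$ and $\Lambda$.
\item[2)] A family is relatively compact in the $C^\infty$ topology if and only if $\hh$ and each of the invariants $a_j(0)$, $j\ge0$, is bounded on it.
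\end{enumerate}
\end{thm}

The operators $\Delta_k=\nabla^*\nabla$ make sense for any closed Riemannian manifold with a hermitian line bundle and a unitary connection. In the application to isospectral sets we may admit all of these as competitors.

\begin{thm}\label{th0.2}
Let $(X,g,L)$ be a polarized K\"ahler manifold of dimension $n$. Consider all closed Riemannian manifolds, with a hermitian line bundle and a unitary connection, for which $\Delta_0,\dots,\Delta_{N(n)}$ have the same spectra as for $(X,g,L)$. Each of them is a polarized K\"ahler manifold, and they form a compact set in the $C^\infty$ topology.
\end{thm}

Compactness cannot be replaced by uniqueness. Gordon, Kirwin, Schueth and Webb \cite{GKSW} found polarized K\"ahler-Einstein manifolds which are isospectral for all $k$ and not homeomorphic. On the other hand, we do not know the smallest admissible $N$. Our value exceeds the number $n+1$ which appears in \cite{MW}, and we do not prove compactness from $\Spec(\Delta_0)$ alone.

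In section 6 we show that the spectra of all $\Delta_k$ determine the extreme values of the Ricci and holomorphic sectional curvatures, and we return to the spectral determination of K\"ahler-Einstein metrics discussed in \cite{MW}. In section 7 we prove that $\hh$ is proper on the moduli space of polarized manifolds of constant scalar curvature.

Several of our tools have a history. Eigenvalue clusters on high powers of a line bundle were studied by Guillemin and Uribe \cite{GU} and, for the higher levels, by Charles \cite{Ch} and Kordyukov \cite{Ko}. The expansion of the heat kernel around a harmonic oscillator is that of Dai, Liu and Ma \cite{DLM}; see also \cite{MMZ}. We derive the algebraic version that we need. Averaging a perturbation over a cluster goes back to Weinstein \cite{We}. The use of the leading terms of heat invariants follows \cite{OPS2} and \cite{BPP}, and the regularity scale is a variant of the one in \cite{CN}.

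\section{Preliminaries}

A sequence of polarized K\"ahler manifolds $(X_i,g_i,L_i)$ converges to $(X,g,L)$ in the $C^\infty$ topology if there are diffeomorphisms $X\to X_i$, covered by unitary maps $L\to L_i$, such that the pulled back metrics, complex structures and connections converge smoothly. Compactness is meant sequentially, and isomorphic objects are identified. Eigenvalues, heat invariants and $\det\Delta_0$ are continuous in this topology.

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $2n$, with a hermitian line bundle and a unitary connection of curvature $-iF$. Then $a_j(k)=\int_Me_j(x;k)\,dv$. Here $e_j$ is a universal polynomial in the tensors $\nabla^i\Rm$ and $k\nabla^iF$, which is homogeneous of weight $2j$ if these tensors are given weight $i+2$ \cite[Chapter 4]{G}. Hence
\begin{equation}\label{1.1}
a_j(k)=\sum_{l=0}^ja_{j,l}\,k^l ,
\end{equation}
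and each $a_{j,l}$ is a universal linear combination of $a_j(0),\dots,a_j(j)$.

For $k=0$ we write $\Delta$, $a_j$ and $e_j(x)$, and we denote the heat kernel of $\Delta$ by $p_t(x,y)$. Let $s_g$ be the scalar curvature. By Branson, Gilkey and \O rsted \cite{BGO}, for $j\ge3$ there are constants $\alpha_j,\beta_j>0$ such that
\begin{equation}\label{1.2}
(-1)^ja_j=\int_M\left(\alpha_j|\nabla^{j-2}s_g|^2+\beta_j|\nabla^{j-2}\Ric|^2\right)dv+\cdots,
\end{equation}
where the dots stand for integrals of universal contractions of weight $2j$ with at least three factors.

The determinant is defined by $-\log\det\Delta=\zeta'(0)$, where $\zeta$ is the zeta function of the nonzero eigenvalues. Put
$$P_t(x)=\sum_{j=0}^ne_j(x)\,t^{j-n}.$$
Splitting the Mellin transform at $t=1$, we get
\begin{equation}\label{1.3}
\begin{split}
-\log\det\Delta=&\int_0^1\!\int_M\bigl(p_t(x,x)-P_t(x)\bigr)\,dv\,\frac{dt}t
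+\int_1^\infty\bigl(\Tr e^{-t\Delta}-1\bigr)\frac{dt}t\\
&-\sum_{j<n}\frac{a_j}{n-j}+\gamma\,(a_n-1),
\end{split}
\end{equation}
where $\gamma$ is Euler's constant. The second integral is nonnegative.

\section{Heat invariants and curvature}

Let $(X,g,L)$ be a polarized K\"ahler manifold and fix $x\in X$. Choose holomorphic coordinates centered at $x$ and a holomorphic frame of $L$ with squared norm $e^{-\varphi}$ such that
\begin{equation}\label{2.1}
\varphi=|z|^2-\tfrac14R_{i\overline jp\overline q}\,z_i\overline z_jz_p\overline z_q+O(|z|^5).
\end{equation}
Repeated indices are summed. Then $\omega=i\partial\overline\partial\varphi$, the $R_{i\overline jp\overline q}$ are the components of the curvature tensor at $x$, and $r_{i\overline j}=R_{i\overline jp\overline p}$ is the Ricci tensor. Consider the operator
\begin{equation}\label{2.2}
V=\tfrac12R_{i\overline jp\overline q}\,y_jy_q\frac{\partial^2}{\partial y_i\partial y_p}
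+r_{i\overline j}\,y_j\frac{\partial}{\partial y_i}
\end{equation}
on $\C[y_1,\dots,y_n]$. Let $V_m=V_m(x)$ be its restriction to the homogeneous polynomials of degree $m$. It is self-adjoint for the unitarily invariant inner product, and $V_1$ is the Ricci endomorphism.

\begin{lem}\label{l2.1}
For every even $w\ge2$ we have $|\Rm|^w\le C(n,w)\Tr V_2^w$.
\end{lem}

\begin{proof}
Regard $R$ as a self-adjoint endomorphism of $\C^n\otimes\C^n$. It vanishes on skew tensors and takes values in symmetric tensors. On symmetric tensors, $V_2=R+r\otimes1+1\otimes r$. With Hilbert-Schmidt norms we obtain
$$\Tr(V_2R)=|R|^2+2|r|^2\ge|R|^2 .$$
Hence $|R|\le|V_2|$. Since the eigenvalues of $V_2$ are real and $w$ is even, $|V_2|^w\le C\Tr V_2^w$.
\end{proof}

By (\ref{0.1}), $e^{-t\square_k}=e^{nkt/2}e^{-t\Delta_k/2}$. So the kernel of $e^{-t\square_k}$ at $(x,x)$ has an expansion of the form
\begin{equation}\label{2.3}
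\sum_{w,l\ge0}b_{w,l}(x)\,k^l\,t^{w+l-n},\qquad t\to0 .
\end{equation}
By (\ref{1.1}), $\int_Xb_{w,l}\,dv$ is a universal linear combination of the $a_j(k)$ with $0\le j,k\le w+l$. Our aim is to recover $\Tr V_m^w$ from finitely many of the $b_{w,l}$. To this end we sum (\ref{2.3}) over $l$.

In the chosen frame, $\square_k=-g^{i\overline j}(\partial_i-k\,\partial_i\varphi)\overline\partial_j$. Give $z$ and $\overline z$ degree $1$, the derivatives degree $-1$, $t$ degree $2$ and $k$ degree $-2$. By (\ref{2.1}), the Taylor expansion of $\square_k$ at $0$ is
\begin{equation}\label{2.4}
\square_k\sim\cL+\sum_{\nu\ge2}O_\nu,\qquad \cL=(k\overline z_i-\partial_i)\overline\partial_i .
\end{equation}
Here $O_\nu$ is homogeneous of degree $\nu-2$, affine in $k$, and of order at most two. It belongs to the algebra $\cW$ of differential operators with polynomial coefficients. One checks directly that
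\begin{equation}\label{2.5}
K(t,z)=\left(\frac{k}{2\pi(1-e^{-kt})}\right)^n\exp\left(-\frac{k|z|^2}{e^{kt}-1}\right)
\end{equation}
satisfies $(\partial_t+\cL)K=0$. The derivation $\ad\cL$ preserves the linear span of the generators of $\cW$. Hence $\sigma_t=\exp(-t\ad\cL)$ is a group of automorphisms of $\cW$. Define $D_\mu(t)\in\cW$ by $D_0=1$, $D_1=0$ and
\begin{equation}\label{2.6}
D_\mu(t)=-\sum_{\nu=2}^\mu\int_0^t\sigma_{t-\tau}\bigl(O_\nu D_{\mu-\nu}(\tau)\bigr)\,d\tau .
\end{equation}
Let $f_w(t)$ be the value of $D_{2w}(t)K$ at $z=0$ and $k=1$.

\begin{lem}\label{l2.2}
The function $f_w$ is meromorphic near $t=0$, with Laurent series
$$f_w(t)=\sum_{l\ge0}b_{w,l}(x)\,t^{w+l-n}.$$
\end{lem}

\begin{proof}
Fix $k\in\Z$ and put $G=(2\pi t)^{-n}e^{-|z|^2/t}$. Consider formal series $G\sum_{\delta\ge0}Q_\delta$, where $Q_\delta\in\C[z,\overline z,t,t^{-1}]$ is homogeneous of degree $\delta$. The operator $\partial_t+\square_k$ acts on them through (\ref{2.4}).

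There is at most one solution of $(\partial_t+\square_k)u=0$ of this form with $Q_0=1$. Indeed, let $GQ_\delta$ be the lowest term of the difference of two solutions. Then $\delta>0$, and $GQ_\delta$ solves the Euclidean heat equation for $t>0$. It is a Schwartz function of $z$, and its $L^1$ norm is a constant times $t^{\delta/2}$. So it has initial value zero and vanishes.

The Minakshisundaram-Pleijel expansion of the heat kernel of $\square_k$, with second argument $x$, has the form
$$(2\pi t)^{-n}e^{-d(z,0)^2/2t}\sum_jt^ju_j(z),\qquad u_0(0)=1,$$
and solves the heat equation formally \cite[\S2.5]{BGV}. Since $d(z,0)^2=2|z|^2+O(|z|^3)$, Taylor expansion in $z$ turns it into a solution of the above kind. Its value at $z=0$ is (\ref{2.3}).

On the other hand, (\ref{2.6}) says that $\partial_tD_\mu+[\cL,D_\mu]=-\sum_\nu O_\nu D_{\mu-\nu}$. Therefore
$$(\partial_t+\cL)(D_\mu K)+\sum_{\nu=2}^\mu O_\nu(D_{\mu-\nu}K)=0 .$$
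The operator $D_\mu$ is a finite sum of monomials of $\cW$ whose coefficients are entire in $(t,k)$, and it is homogeneous of degree $\mu$. The quotient $K/G$ is a power series in $kt$ and $k|z|^2$ with constant term $1$, convergent for $|kt|<2\pi$. Expanding in $k$, we get
$$D_\mu K=G\sum_{l\ge0}k^lQ_{\mu,l},$$
with $Q_{\mu,l}\in\C[z,\overline z,t,t^{-1}]$ homogeneous of degree $\mu+2l$. The sum over all $\mu$ and $l$ has finitely many terms in each degree and is again a solution with $Q_0=1$. The two solutions coincide. Put $z=0$, where the terms with odd $\mu$ vanish. Since $k$ is arbitrary, we may compare the coefficients of $k^lt^{w+l-n}$, and the lemma follows.
\end{proof}

Let $\C(e^t)$ be the field of rational functions of $e^t$. The function $t$ is transcendental over this field, so the elements of $\C(e^t)[t]$ have well defined coefficients.

\begin{lem}\label{l2.3}
The function $f_w$ belongs to $\C(e^t)[t]$ and has degree at most $w$ in $t$. For $t>0$, the coefficient of $t^w$ equals
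$$\frac{(-1)^w}{(2\pi)^n\,w!}\sum_{m\ge0}e^{-mt}\,\Tr V_m^w .$$
\end{lem}

\begin{proof}
Let $k=1$. The algebra $\cW$ is generated by
$$A_i=\overline\partial_i,\quad A_i^+=\overline z_i-\partial_i,\quad U_i=\partial_i,\quad U_i^+=z_i-\overline\partial_i .$$
We have $[A_i,A_j^+]=[U_i,U_j^+]=\delta_{ij}$, and the other commutators vanish. Moreover $\cL=A_i^+A_i$. Thus $\sigma_t$ multiplies $A_i$ by $e^t$ and $A_i^+$ by $e^{-t}$, and it fixes $U_i$ and $U_i^+$.

From (\ref{2.1}) we obtain
$$O_2=R_{i\overline jp\overline q}\,z_p\overline z_q\left(A_j^+-\tfrac12\overline z_j\right)A_i .$$
Insert $z_p=A_p+U_p^+$ and $\overline z_q=A_q^++U_q$. By the symmetry of $R$ in $j$ and $q$,
$$O_2=\tfrac12R_{i\overline jp\overline q}\,(A_p+U_p^+)(A_q^+A_j^+-U_qU_j)A_i .$$
Decompose $O_2$ into eigenvectors of $\ad\cL$. The component with eigenvalue zero is
$$\tfrac12R_{i\overline jp\overline q}\,A_pA_q^+A_j^+A_i
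=\tfrac12R_{i\overline jp\overline q}\,A_j^+A_q^+A_iA_p+r_{i\overline j}\,A_j^+A_i .$$
It contains neither $U$ nor $U^+$. If $A_i^+$ and $A_i$ act on $\C[y]$ as $y_i$ and $\partial/\partial y_i$, it becomes the operator (\ref{2.2}), and we denote it by $V$ as well.

For integers $\lambda,\lambda'$, the integral $\int_0^te^{-\lambda(t-\tau)}e^{\lambda'\tau}\tau^d\,d\tau$ lies in $\C[e^{\pm t}][t]$. Its degree in $t$ is $d+1$ if $\lambda+\lambda'=0$, and $d$ otherwise. By induction, (\ref{2.6}) shows that $D_\mu\in\cW\otimes\C[e^{\pm t}][t]$ has degree at most $\mu/2$ in $t$. It also shows that the coefficient of $t^w$ in $D_{2w}$ is $(-V)^w/w!$. In fact, only $\nu=2$ and the leading term $(-\tau V)^{w-1}/(w-1)!$ of $D_{2w-2}$ can contribute to it, and of $O_2$ only the component $V$ raises the degree.

By (\ref{2.5}), $(YK)(t,0)\in\C(e^t)$ for all $Y\in\cW$. It remains to show that
\begin{equation}\label{2.7}
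(YK)(t,0)=(2\pi)^{-n}\sum_{m\ge0}e^{-mt}\,\Tr Y_m
\end{equation}
if $Y$ is a polynomial in the $A_i$ and $A_i^+$. Here $Y_m$ is the diagonal block of $Y$ on the polynomials of degree $m$ in $y$. We may assume that $Y=(A^+)^\alpha A^{\alpha'}$. Put $\theta=(e^t-1)^{-1}$. Then $A^{\alpha'}K=(-\theta z)^{\alpha'}K$, and
$$A_i^+(QK)=\bigl((1+\theta)\overline z_iQ-\partial_iQ\bigr)K$$
for every polynomial $Q$. So the left hand side of (\ref{2.7}) is
$$(2\pi)^{-n}(1-e^{-t})^{-n}\,\delta_{\alpha\alpha'}\,\alpha!\,\theta^{|\alpha|}.$$
Compute the right hand side in the monomial basis, using in each variable the identity
$$\sum_{m\ge0}m(m-1)\cdots(m-a+1)\,e^{-mt}=a!\,\theta^a(1-e^{-t})^{-1}.$$
The result is the same. Now take $Y=V^w$.
\end{proof}

\begin{thm}\label{th2.4}
Let $n,w\ge1$. There are an integer $l_0=l_0(n,w)$ and constants $c_{m,l}=c_{m,l}(n,w)$ such that, at every point of every polarized K\"ahler manifold of dimension $n$,
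$$\Tr V_m^w=\sum_{l=0}^{l_0}c_{m,l}\,b_{w,l},\qquad m\ge0 .$$
In particular, each $\int_X\Tr V_m^w\,dv$ is a universal linear combination of the $a_j(k)$ with $0\le j,k\le w+l_0$. If $w$ is even, then
\begin{equation}\label{2.8}
\int_X|\Rm|^w\,dv\le C(n,w)\sum_{j,k=0}^{w+l_0}|a_j(k)| .
\end{equation}
\end{thm}

\begin{proof}
Each $O_\nu$ lies in a finite-dimensional space which depends only on $n$ and $\nu$. By (\ref{2.6}), $f_w$ is a finite sum of universal multilinear expressions in $O_2,\dots,O_{2w}$. Hence the functions $f_w$, for all manifolds and all points, span a finite-dimensional subspace ${\mathcal F}\subset\C(e^t)[t]$.

An element of ${\mathcal F}$ is determined by its Laurent series at $t=0$. Therefore there is an $l_0$ such that the coefficients of $t^{w+l-n}$, $0\le l\le l_0$, span the dual space of ${\mathcal F}$. We get another linear form on ${\mathcal F}$ by taking the coefficient of $t^w$ in $\C(e^t)[t]$, expanding it in powers of $e^{-t}$, and selecting the coefficient of $e^{-mt}$. This form must be a linear combination of the former ones. By Lemmas \ref{l2.2} and \ref{l2.3}, this is the asserted identity. The other statements follow by integration and from Lemma \ref{l2.1}.
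\end{proof}

\section{The regularity scale}

In this section and the next, $(M,g)$ is any closed connected Riemannian manifold of dimension $2n$. Unless indicated otherwise, constants depend only on $n$.

\begin{lem}\label{l3.1}
For every $j\ge3$,
$$\sum_{i=0}^{j-2}\int_M|\nabla^i\Rm|^{2j/(i+2)}\,dv\le C(n,j)\left(|a_j|+\int_M|\Rm|^j\,dv\right).$$
\end{lem}

\begin{proof}
In this proof constants may depend on $j$. Let $N_i$ be the norm of $\nabla^i\Rm$ in $L^{2j/(i+2)}$. Hamilton's interpolation inequality \cite[\S12]{H1} gives $N_i^2\le CN_{i-1}N_{i+1}$ for $1\le i\le j-3$. It is proved by integration by parts, and its constant does not depend on the metric. Hence
\begin{equation}\label{3.1}
N_i\le CN_0^{1-i/(j-2)}N_{j-2}^{i/(j-2)},\qquad0\le i\le j-2 .
\end{equation}
By Young's inequality, $N_i^{2j/(i+2)}\le C(N_0^j+N_{j-2}^2)$. So it suffices to estimate $N_{j-2}^2$.

The Bianchi identities give $\nabla^*\nabla\Rm=\nabla^2\Ric*1+\Rm*\Rm$, where $*$ denotes universal contractions. Commuting derivatives and integrating by parts, we get
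$$N_{j-2}^2=\int_M\nabla^{j-2}\Rm*\nabla^{j-2}\Ric\,dv+\cdots,$$
with dots as in (\ref{1.2}). Together with (\ref{1.2}), this bounds $N_{j-2}^2$ by $C|a_j|$ and finitely many terms
$$T=\left|\int_M\nabla^{i_1}\Rm*\cdots*\nabla^{i_d}\Rm\,dv\right|,\qquad d\ge3,\quad i_1+\dots+i_d=2j-2d .$$
Since $2j-2d\le2(j-3)$, we may assume after integration by parts that all $i_a\le j-3$. H\"older's inequality and (\ref{3.1}) give
$$T\le CN_0^{d-\vartheta}N_{j-2}^\vartheta,\qquad\vartheta=\frac{2j-2d}{j-2}<2 .$$
As $2(d-\vartheta)/(2-\vartheta)=j$, we have $T\le\varepsilon N_{j-2}^2+C_\varepsilon N_0^j$ for every $\varepsilon>0$. Choosing $\varepsilon$ small finishes the proof.
\end{proof}

Put $\ell=2n+2$ and
$$q(y)=\min\Bigl\{1,\ \min_{0\le i\le\ell}|\nabla^i\Rm(y)|^{-1/(i+2)}\Bigr\},\qquad
\rho(x)=\min_{y\in M}\bigl(q(y)+d(x,y)\bigr).$$
Then $0<\rho\le q\le1$, and $\rho$ is $1$-Lipschitz. In particular,
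\begin{equation}\label{3.2}
|\nabla^i\Rm|\le\bigl(2/\rho(x)\bigr)^{i+2}\quad\text{on }B(x,\rho(x)/2),\qquad0\le i\le\ell .
\end{equation}
Write $(u)_B$ for the mean value of $u$ over a ball $B$, and let $d(x,y)<\rho(x)/8$. By (\ref{3.2}) and volume comparison,
\begin{equation}\label{3.3}
\Vol B(y,r)\le C(r/s)^{2n}\Vol B(y,s),\qquad0<s\le r\le\rho(x)/3 .
\end{equation}
The segment inequality \cite[Theorem 2.11]{ChC} gives, for Lipschitz functions $u$,
\begin{equation}\label{3.4}
\bigl(|u-(u)_{B(y,s)}|\bigr)_{B(y,s)}\le Cs\,\bigl(|\nabla u|\bigr)_{B(y,2s)},\qquad0<s\le\rho(x)/32 .
\end{equation}
Neither inequality requires a lower bound for the injectivity radius.

\begin{prop}\label{p3.2}
There is $w_0=w_0(n)\ge n+1$ such that for all integers $w\ge w_0$,
$$\int_M\rho^{-2w}\,dv\le C(n,w)\left(\Vol(M)+|a_w|+\int_M|\Rm|^w\,dv\right).$$
\end{prop}

\begin{proof}
Let $w>n(\ell+3)$. Put $f=\rho^{-2w}$ and
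$$\Phi=1+\sum_{i=0}^{\ell+1}|\nabla^i\Rm|^{2w/(i+2)} .$$
By Lemma \ref{l3.1}, it is enough to show that $\int f\le C(n,w)\int\Phi$ for large $w$.

Let $B_x=B(x,\rho(x)/8)$ and $\cA u(x)=(u)_{B_x}$. If $y\in B_x$, then $x\in B(y,\rho(y)/7)\subset B(x,\rho(x)/3)$. By (\ref{3.3}), $\Vol B(y,\rho(y)/7)\le C\Vol B_x$. Fubini's theorem now gives
\begin{equation}\label{3.5}
\int_M\cA u\,dv\le C_1\int_Mu\,dv,\qquad u\ge0 .
\end{equation}
We claim that
\begin{equation}\label{3.6}
f\le C_2(31/32)^{2w}\,\cA f+C(n,w)\,\cA\Phi ,
\end{equation}
where $C_2$, like $C_1$, depends only on $n$. Granting this, choose $w_0$ so large that $C_1C_2(31/32)^{2w_0}\le1/2$. Since $f$ is bounded, the proposition follows by integrating (\ref{3.6}).

To prove the claim, fix $x$, write $\varrho=\rho(x)$, and choose $y$ with $\varrho=q(y)+d(x,y)$.

Suppose first that $d(x,y)\ge\varrho/16$. Let $x'$ be the point at distance $\varrho/16$ from $x$ on a minimal geodesic to $y$. Then $\rho(x')\le15\varrho/16$, so $\rho\le31\varrho/32$ on $B(x',\varrho/32)$. This ball lies in $B_x$, and by (\ref{3.3}) its volume is at least $C_2^{-1}\Vol B_x$. Hence $f(x)\le C_2(31/32)^{2w}\cA f(x)$.

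Now suppose that $d(x,y)<\varrho/16$. If $q(y)=1$, then $f(x)=1\le\cA\Phi(x)$. Otherwise there is an $i\le\ell$ such that $u=|\nabla^i\Rm|$ satisfies $u(y)=q(y)^{-i-2}\ge\varrho^{-i-2}$. Put $p=2w/(\ell+3)>2n$ and $B^a=B(y,2^{-a}\varrho/32)$, $a\ge0$. Since $B(y,\varrho/16)\subset B_x$, it follows from (\ref{3.3}), (\ref{3.4}) and H\"older's inequality that
$$\bigl|(u)_{B^{a+1}}-(u)_{B^a}\bigr|\le C\varrho\,2^{-a(1-2n/p)}\bigl(|\nabla u|^p\bigr)_{B_x}^{1/p}.$$
Sum over $a$. We have $(u)_{B^0}\le C(u)_{B_x}$, $|\nabla u|\le|\nabla^{i+1}\Rm|$ and $p\le2w/(i+3)$. With $Y=\varrho^{2w}\cA\Phi(x)$ we therefore obtain
$$1\le\varrho^{i+2}u(y)\le C(n,w)\left(Y^{(i+2)/2w}+Y^{(i+3)/2w}\right).$$
So $Y$ is bounded from below, that is, $f(x)\le C(n,w)\cA\Phi(x)$. This proves (\ref{3.6}).
\end{proof}

\section{The determinant}

An integral bound for $\rho^{-1}$ does not exclude large curvature on sets of very small volume. We show that such sets make a large positive contribution to (\ref{1.3}), which cannot be cancelled by the rest of the manifold.

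\begin{lem}\label{l4.1}
There is a constant $C_0$ such that for all $x\in M$ and $t>0$,
$$E_t(x):=p_t(x,x)-P_t(x)+C_0\,t\,\rho(x)^{-2n-2}\ge0 .$$
\end{lem}

\begin{proof}
By (\ref{3.2}) we have
\begin{equation}\label{4.1}
|e_j|\le C\rho^{-2j},\qquad0\le j\le n .
\end{equation}
If $t\ge\rho(x)^2$, it follows that $|P_t(x)|\le Ct\rho(x)^{-2n-2}$, and we use $p_t\ge0$.

Let $t\le\rho(x)^2$. After multiplying $g$ by $\rho(x)^{-2}$, we may assume that $|\nabla^i\Rm|\le2^{i+2}$ on $B(x,1/2)$ for $i\le\ell$, and we must show that $p_t(x,x)\ge P_t(x)-Ct$ for $t\le1$. On a ball $\Omega\subset T_xM$ of radius depending only on $n$, the map $\exp_x$ is an immersion. In linear coordinates, the metric $\widetilde g=\exp_x^*g$ is uniformly equivalent to the Euclidean one and bounded in $C^\ell$ \cite{E}, \cite[\S4]{H2}.

Let $\widetilde p_t$ be the Dirichlet heat kernel of $(\Omega,\widetilde g)$. If $\psi\ge0$ on $M$, then $(e^{-t\Delta}\psi)\circ\exp_x$ is a nonnegative solution of the heat equation on $\Omega$. By the maximum principle, it dominates the Dirichlet solution with the same initial value. Letting $\psi$ tend to $\delta_x$, we get
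$$p_t(x,x)\ge\widetilde p_t(0,0).$$

Let $u_0,\dots,u_n$ be the Minakshisundaram-Pleijel coefficients of $\widetilde g$ with center $0$. They are given by $u_0=(\det\widetilde g)^{-1/4}$ and
$$u_{j+1}(\xi)=-u_0(\xi)\int_0^1s^j\bigl(u_0^{-1}\Delta_{\widetilde g}u_j\bigr)(s\xi)\,ds .$$
Since $\ell=2n+2$, they are bounded in $C^2$. Let $\chi$ be a fixed cutoff function in $\Omega$, equal to $1$ near $0$, and put
$$\Pi_t(\xi)=\chi(\xi)\,(4\pi t)^{-n}e^{-|\xi|^2/4t}\sum_{j=0}^nt^ju_j(\xi).$$
Then $\Pi_t\to\delta_0$ as $t\to0$, and $\Pi_t(0)=P_t(x)$. Where $\chi=1$, we have
$$(\partial_t+\Delta_{\widetilde g})\Pi_t=(4\pi)^{-n}e^{-|\xi|^2/4t}\,\Delta_{\widetilde g}u_n .$$
Thus $|(\partial_t+\Delta_{\widetilde g})\Pi_t|\le C$ on $\Omega$ for $t\le1$. The Dirichlet heat semigroup is a contraction on $L^\infty$, so Duhamel's formula gives $|\widetilde p_t(0,0)-P_t(x)|\le Ct$.
\end{proof}

\begin{prop}\label{p4.2}
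Let $I=\int_M\rho^{-2n-2}\,dv$. Then
\begin{equation}\label{4.2}
-\log\det\Delta\ge-C(1+I).
\end{equation}
If $I\le\Lambda$ and $-\log\det\Delta\le\Lambda$, then $\rho^{-1}$, $\inj(M)^{-1}$ and $\diam(M)$ are bounded in terms of $n$ and $\Lambda$.
\end{prop}

\begin{proof}
By (\ref{4.1}), $|a_j|\le CI$ for $j\le n$. Hence (\ref{1.3}) and Lemma \ref{l4.1} give
\begin{equation}\label{4.3}
0\le\int_0^1\!\int_ME_t\,dv\,\frac{dt}t\le-\log\det\Delta+C(1+I).
\end{equation}
This proves (\ref{4.2}).

Fix $x\in M$ and put $r=\rho(x)/3$ and $v=r^{-2n}\Vol B(x,r)$. Let $0<s\le r$, $t=s^2$ and $B=B(x,s)$. By (\ref{3.3}), the function $\psi=\max\{s-d(x,\cdot),0\}$ satisfies $\|\nabla\psi\|^2\le Cs^{-2}\|\psi\|^2$. The integral of $p_t(y,y)$ over $B$ is the trace of the positive operator $1_Be^{-t\Delta}1_B$. By Jensen's inequality,
$$\int_Bp_t(y,y)\,dv\ge\frac{\langle e^{-t\Delta}\psi,\psi\rangle}{\|\psi\|^2}
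\ge\exp\left(-t\,\frac{\|\nabla\psi\|^2}{\|\psi\|^2}\right)\ge c_3>0 .$$
On $B$ we have $\rho\ge s$, and so $|P_t|\le C_3s^{-2n}$ by (\ref{4.1}). Since $E_t\ge0$ everywhere,
$$\int_ME_t\,dv\ge\int_BE_t\,dv\ge c_3-C_3\,v\,(r^2/t)^n .$$
The right hand side is at least $c_3/2$ for $(2C_3v/c_3)^{1/n}r^2\le t\le r^2$. Inserting this in (\ref{4.3}), we obtain
$$\frac{c_3}{2n}\log\frac{c_3}{2C_3v}\le-\log\det\Delta+C(1+I).$$

Under our assumptions it follows that $\Vol B(x,\rho(x)/3)\ge c\,\rho(x)^{2n}$ for all $x$, with $c=c(n,\Lambda)>0$. On this ball $\rho\le2\rho(x)$. Therefore
$$\Lambda\ge I\ge2^{-2n-2}\,c\,\rho(x)^{-2}.$$
So $\rho$ is bounded from below. Consequently the curvature is bounded, and balls of a fixed radius have volume bounded from below. By \cite[\S4]{CGT}, the injectivity radius is bounded from below. Finally, $M$ is connected and $\Vol(M)\le I$, so a packing argument bounds the diameter.
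\end{proof}

\section{Isospectral sets}

Fix an even integer $w\ge w_0(n)$. With $l_0$ as in Theorem \ref{th2.4}, put
$$N(n)=\max\{4,\ 1+l_0(n,1),\ 2+l_0(n,2),\ w+l_0(n,w)\}.$$

\smallskip
\noindent
{\bf Proof of Theorem \ref{th0.1}.}
Let $\|a\|^2$ be the sum in (\ref{0.3}). The volume is $(4\pi)^na_0$. By (\ref{2.8}) and Proposition \ref{p3.2},
$$I\le\int_X\rho^{-2w}\,dv\le C\|a\| .$$
Then (\ref{4.2}) gives $\hh\ge\|a\|^2-C\|a\|-C$. Thus $\hh$ is bounded from below. An upper bound for $\hh$ bounds $\|a\|$, $I$ and $-\log\det\Delta_0$ from above. Part 1) now follows from Proposition \ref{p4.2}.

In part 2) the condition is necessary, by continuity. Conversely, let $(X_i,g_i,L_i)$ be a sequence on which $\hh$ and each $a_j(0)$ is bounded. By 1), the curvature, the volume and the Sobolev constants are uniformly bounded. Lemma \ref{l3.1} bounds every $\nabla^j\Rm$ in $L^2$, and the Sobolev inequalities then bound it pointwise. By the Cheeger-Gromov compactness theorem \cite{H2}, we may pass to a subsequence and identify all $X_i$ with one manifold $X$ in such a way that $g_i\to g$ smoothly.

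The complex structures $J_i$ are orthogonal and parallel with respect to $g_i$. So they are bounded in every $C^m$, and we may assume that they converge. The limit $(X,g,J)$ is K\"ahler.

The classes $[\omega_i]/2\pi$ are integral and converge, so they are eventually constant. The torsion of $H^2(X,\Z)$ is finite. Hence we may assume that all $L_i$ are the same smooth hermitian line bundle $L$. Write their connections as $\nabla^i=\nabla^1-\sqrt{-1}\,\eta_i$, so that $d\eta_i=\omega_i-\omega_1$. After a gauge transformation, $\eta_i$ is coclosed with respect to $g$, and its harmonic part lies in a fixed bounded fundamental domain for $2\pi H^1(X,\Z)$. By elliptic estimates, a subsequence of the $\eta_i$ converges smoothly. The limit connection has curvature $-\sqrt{-1}\,\omega$. This form is of type $(1,1)$, so the connection defines a holomorphic structure on $L$. \qed

\medskip

For Theorem \ref{th0.2} we also need to know that the K\"ahler condition can be heard.

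\begin{prop}\label{p5.1}
Let $(M,g)$ be a closed Riemannian manifold with a hermitian line bundle and a unitary connection of curvature $-iF$. Suppose that $\Delta_0,\dots,\Delta_4$ have the same spectra as on a polarized K\"ahler manifold $X$. Then $g$ is a K\"ahler metric with K\"ahler form $F$.
\end{prop}

\begin{proof}
The scalar spectrum shows that $M$ is connected and has the same dimension $2n$, volume and total scalar curvature as $X$. By (\ref{1.1}), the numbers $a_{j,l}$ with $j\le4$ also agree.

Let $\pm i\lambda_1,\dots,\pm i\lambda_n$ be the eigenvalues of $F$ with respect to $g$. By homogeneity, $a_{j,j}$ involves only undifferentiated factors $F$. It is therefore given by Mehler's formula for a constant field:
$$\sum_ja_{j,j}u^j=(4\pi)^{-n}\int_M\prod_{a=1}^n\frac{u\lambda_a}{\sinh u\lambda_a}\,dv .$$
Let $S_1=\sum\lambda_a^2$ and $S_2=\sum\lambda_a^4$. The coefficients of $u^2$ and $u^4$ in the product are $-S_1/6$ and $S_1^2/72+S_2/180$. On $X$ all $\lambda_a^2$ equal $1$. Comparing $a_{2,2}$ we get $\int_M(S_1-n)\,dv=0$, and then comparing $a_{4,4}$ we get
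$$\int_M\Bigl(\frac1{72}(S_1-n)^2+\frac1{180}\sum_a(\lambda_a^2-1)^2\Bigr)dv=0 .$$
Thus $F=g(J\cdot,\cdot)$ for an orthogonal almost complex structure $J$. Since $dF=0$ and $*F=F^{n-1}/(n-1)!$, the form $F$ is harmonic.

We now use real orthonormal frames and full tensor norms, with $R_{1212}>0$ on the sphere. For harmonic $F$, Gilkey's formula for the heat coefficient of weight six \cite[Theorem 4.1.6]{G} gives
\begin{equation*}
\begin{split}
-360(4\pi)^na_{3,2}=\int_M\bigl(&-4|\nabla F|^2+6R_{abcd}F_{ab}F_{cd}\\
&-4\Ric_{ab}F_{ac}F_{bc}+5s_g|F|^2\bigr)dv .
\end{split}
\end{equation*}
The Weitzenb\"ock formula reads
$$\int_MR_{abcd}F_{ab}F_{cd}\,dv=\int_M\bigl(|\nabla F|^2+2\Ric_{ab}F_{ac}F_{bc}\bigr)dv .$$
As $F_{ac}F_{bc}=\delta_{ab}$, it follows that
$$-360(4\pi)^na_{3,2}=\int_M\bigl(2|\nabla F|^2+(10n+8)s_g\bigr)dv .$$
The same formula holds on $X$, where $\nabla\omega=0$. Hence $\nabla F=0$.
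\end{proof}

\noindent
{\bf Proof of Theorem \ref{th0.2}.}
By Proposition \ref{p5.1}, every member of the isospectral set is a polarized K\"ahler manifold of dimension $n$. The height and all $a_j(0)$ are constant on the set, so it is relatively compact by Theorem \ref{th0.1}. It is closed because the eigenvalues are continuous. \qed

\section{K\"ahler-Einstein metrics}

So far we have used Theorem \ref{th2.4} only for $m=2$. The other levels give exact information about the curvature. For a unit vector $v\in T^{1,0}X$, let $H(v)=R_{i\overline jp\overline q}v_i\overline v_jv_p\overline v_q$ be the holomorphic sectional curvature.

\begin{cor}\label{c6.1}
The spectra of $\Delta_k$, $k\ge0$, determine the distribution of the eigenvalues of the Ricci tensor over $X$, and the distribution of $H$ over the unit tangent bundle. In particular, they determine the minimum and the maximum of the Ricci curvature and of the holomorphic sectional curvature.
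\end{cor}

\begin{proof}
A measure with compact support on the line is determined by its moments. For the Ricci tensor the moments are $\int_X\Tr V_1^w\,dv$, and Theorem \ref{th2.4} applies.

Let $d_m$ be the dimension of the space of homogeneous polynomials of degree $m$. If $|\alpha|=|\alpha'|=p$, the trace of $y^\alpha\partial_y^{\alpha'}$ on this space is $d_m\,m(m-1)\cdots(m-p+1)$ times the mean of $\overline v^\alpha v^{\alpha'}$ over the unit sphere. Write $V^w$ with all derivatives on the right. By (\ref{2.2}), its part of highest order $2w$ corresponds to the polynomial $(H/2)^w$. Hence
$$\lim_{m\to\infty}\frac{\Tr V_m^w(x)}{d_m\,m^{2w}}$$
is the mean of $(H/2)^w$ over the unit sphere at $x$, and the convergence is uniform in $x$. Integrate over $X$ and apply Theorem \ref{th2.4} again.
\end{proof}

\begin{cor}\label{c6.2}
If, in Theorem \ref{th0.2}, the metric $g$ is K\"ahler-Einstein, then every member of the isospectral set is K\"ahler-Einstein with the same Einstein constant.
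\end{cor}

\begin{proof}
By Theorem \ref{th2.4} and the choice of $N(n)$, the integral $\int_X\Tr(V_1-\lambda)^2\,dv$ is constant on the set, for every real $\lambda$.
\end{proof}

For $c_1(X)\le0$ the K\"ahler-Einstein metric in a class is unique. It is therefore singled out in its class by the spectra, without the condition on the $L^2$ metric of the determinant line that is imposed in \cite[Corollary 0.2]{MW}. This is what M\"uller and Wendland expected. We note that inside a fixed K\"ahler class this conclusion is elementary: by the Chern-Weil identities, $a_2(0)$ is there a nonconstant affine function of Calabi's functional $\int s_g^2\,dv$. In Corollary \ref{c6.2} neither the class nor the manifold is fixed.

\section{Moduli spaces}

Let ${\mathfrak M}_n$ be the set of isomorphism classes of polarized K\"ahler manifolds of dimension $n$ with constant scalar curvature, with the $C^\infty$ topology. The complex geometry of such moduli spaces, and their Weil-Petersson metric, are treated in \cite{FS} and \cite[\S8]{MW}.

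\begin{thm}\label{th7.1}
The function $\hh$ is continuous and bounded from below on ${\mathfrak M}_n$, and the sets $\{\hh\le\Lambda\}$ are compact. In particular, $\hh$ attains its minimum on every nonempty closed subset of ${\mathfrak M}_n$.
\end{thm}

\begin{proof}
Let $\hh\le\Lambda$. In the proof of Theorem \ref{th0.1} we bounded $\rho$ and the injectivity radius from below. In particular $\Rm$ and $\nabla\Rm$ are bounded. So there are harmonic charts of a fixed size in which $g$ is bounded in $C^{2,\alpha}$.

Since $s_g$ is constant, the Ricci form is harmonic. Thus we have the elliptic system
$$g^{ab}\partial_a\partial_bg=-2\Ric+Q(g,\partial g),\qquad\nabla^*\nabla\Ric=\Rm*\Ric ,$$
where $Q$ is quadratic in $\partial g$. Suppose that $g$ is bounded in $C^{m,\alpha}$ for some $m\ge2$. By interior Schauder estimates, the second equation bounds $\Ric$ in $C^{m,\alpha}$, and then the first bounds $g$ in $C^{m+1,\alpha}$. Hence all derivatives of the curvature are bounded, and so is each $a_j(0)$.

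By Theorem \ref{th0.1}, the set $\{\hh\le\Lambda\}$ is relatively compact. Constant scalar curvature and the inequality $\hh\le\Lambda$ pass to smooth limits.
\end{proof}

For curves of a fixed genus $\ge2$ and a fixed degree of $L$, the heat invariants are constant. Theorem \ref{th7.1} then says that $-\log\det\Delta$ is proper on the moduli space of curves, which is the result of Wolpert \cite{Wo} mentioned in the introduction.

\begin{remark}
The determinant cannot be omitted from (\ref{0.3}), nor the value $k=0$ from Theorem \ref{th0.2}. Flat principally polarized abelian varieties form a noncompact family on which all $a_j(k)$ are constant, and so are the spectra of all $\Delta_k$ with $k\ne0$. For $n\ge2$ the Ray-Singer torsions of all $L^k$ are constant on this family as well. So the analytic torsion, which replaces the determinant in the extremal problem of \cite{MW}, cannot replace it in the compactness problem.
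\end{remark}

\end{document}
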